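\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\setlist[enumerate]{label={\upshape(\arabic*)},leftmargin=*}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjlin}{Conjecture $\mathrm F_{\mathrm{lin}}$}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\coh}{\mathrm{coh}}
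\newcommand{\Flin}{\mathrm F_{\mathrm{lin}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cores}{Cores}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\title[Fibrations with many pseudo-split fibres]{Rational points on fibrations\\ with many pseudo-split fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the fibration method to fibrations over the projective line whose local points must be sought on several components of a degenerate fibre. Over $\Q$, under a condition on the Brauer group of the generic fibre, the method works unconditionally with arbitrary fibres over the rational points and any number of pseudo-split fibres over quadratic points. In particular, the Brauer--Manin obstruction controls the rational points of
$(x_1^2-ay_1^2)(x_2^2-by_2^2)(x_3^2-aby_3^2)=P(t)$
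whenever $P$ has a simple rational root and its irreducible factors have degree at most $2$. The proof is a counting argument that needs no information on the values of the quadratic factors. Under Schinzel's hypothesis, we also treat polynomials of any degree represented by norms from generic extensions of prime degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth and proper variety over a number field $k$. As Manin observed, global reciprocity confines $X(k)$ to a closed subset $X(\A_k)^{\Br(X)}$ of the space of adelic points. Colliot-Th\'el\`ene expects this to be the only constraint for rationally connected varieties.

\begin{conj}[\cite{ct03}]\label{conj:ct}
If $X$ is rationally connected, then $X(k)$ is dense in $X(\A_k)^{\Br(X)}$.
\end{conj}

An inductive approach to this conjecture leads to the following question.

\begin{question}\label{q}
Let $X$ be smooth, proper and irreducible, and let $f:X\to\P^1_k$ be dominant, with rationally connected geometric generic fibre. Suppose that $X_c(k)$ is dense in $X_c(\A_k)^{\Br(X_c)}$ for the rational points $c$ of some Hilbert subset of $\P^1_k$. Is $X(k)$ dense in $X(\A_k)^{\Br(X)}$?
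\end{question}

The difficulty comes from the fibres that are not \emph{split}, that is, those with no geometrically irreducible component of multiplicity $1$. Harari \cite{har94,har97} gave a positive answer when all fibres over $\A^1_k$ are split. Harpaz and Wittenberg \cite{hw} reduced the general case to an arithmetic statement now called Conjecture~F. Matthiesen \cite{mat} proved enough of it to settle Question~\ref{q} when $k=\Q$ and the non-split fibres lie over rational points.

Much less is known about non-split fibres over points of higher degree. Harpaz, Wei and Wittenberg \cite{hww} answered the question when the non-split locus has degree at most $2$. They and Browning and Schindler \cite{bs} covered many cases of degree $3$. Kai \cite{kai} obtained results over all number fields for fibres over rational points with abelian splitting fields. Over $\Q$, Achenjang and Woo \cite{aw} added one imaginary quadratic point, for a class of fibrations that includes conic bundles. Sieve methods apply to more points when, for each of them, few primes lack a factor of degree $1$ in the splitting field \cite{shute}.

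The framework of \cite{hw,hww} selects one component in each degenerate fibre and looks for local points on it. Following \cite{lss}, call the fibre $X_m$ over a closed point $m$ \emph{pseudo-split} if each element of $\Gal(\bar k/k(m))$ fixes a geometric component of multiplicity $1$, which may depend on the element. Such a fibre imposes no condition of local solubility at large primes. It can still affect the Brauer--Manin obstruction on the smooth fibres. The standard example is
\begin{equation}\label{eq:ex}
(x_1^2-ay_1^2)(x_2^2-by_2^2)(x_3^2-aby_3^2)=P(t),
\end{equation}
whose smooth fibres can have points everywhere locally and yet no rational point (see \cite[Exercise~5]{cf} and \cite{ct14}). The obstruction depends on the parity of the number of prime factors of $P(t)$ that are inert in both $k(\sqrt a)$ and $k(\sqrt b)$, and the reciprocity law does not determine this parity. Loughran and Matthiesen \cite[\S1]{lm} point out that Conjecture~\ref{conj:ct} is open for multinorm equations of this kind, and that the method of \cite{hw} does not reach them.

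Our main theorem allows an unbounded number of such fibres over quadratic points. We say that a Brauer class of the generic fibre $X_\eta$ is \emph{vertical at $m$} if its residues along the components of multiplicity $1$ of $X_m$ all come from one character of $\Gal(\bar k/k(m))$. It is \emph{coherent at $m$} if they come from characters of the stabilisers of these components, and any two of these characters agree where both are defined (Definition~\ref{def:coh}). Let $\Br_\coh(X_\eta)$ be the group of classes that are coherent at every closed point.

\begin{thm}[see Theorem~\ref{th:quad}]\label{th:main}
Question~\ref{q} has a positive answer if $k=\Q$ and the following conditions hold:
\begin{enumerate}[label={\upshape(\alph*)}]
\item the fibres over the closed points of degree $\geq2$ are pseudo-split;
\item every class in $\Br_\coh(X_\eta)$ is vertical at all points of degree $\geq3$;
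\item every class in $\Br_\coh(X_\eta)$ that is vertical at all rational points is vertical at all points of degree $2$.
\end{enumerate}
\end{thm}

Conditions (b) and (c) ask nothing at a point whose fibre is split. For norm equations, one simple rational root ensures (c).

\begin{cor}[see Corollary~\ref{cor:norm}]\label{cor:intro}
Let $a,b\in\Q^*$. Let $P\in\Q[t]$ have a simple rational root and no irreducible factor of degree $\geq3$. Then Conjecture~\ref{conj:ct} holds for the smooth and proper models of~\eqref{eq:ex}.
\end{cor}

Using several components also enlarges the scope of Schinzel's hypothesis. Consider $N_{L/k}(z)=P(t)$, with $L/k$ of prime degree. The work of \cite{ctss}, \cite{wei} and \cite[\S9]{hw} shows that Schinzel's hypothesis implies Conjecture~\ref{conj:ct} when the Galois closure of $L/k$ is solvable. We obtain the generic case.

\begin{thm}[see Corollary~\ref{cor:prime}]\label{th:sp}
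Assume Schinzel's hypothesis. Let $P\in k[t]$ be nonzero. Let $L/k$ have prime degree $p$ and Galois closure with group $S_p$. If the discriminant of $L/k$ is not a square in $k(a)$ for any root $a$ of $P$, then Conjecture~\ref{conj:ct} holds for the smooth and proper models of $N_{L/k}(z)=P(t)$.
\end{thm}

These results fall short of a general answer to Question~\ref{q}. In particular, we prove nothing unconditional about fibres over non-rational points that fail to be pseudo-split.

The proof of Theorem~\ref{th:main} considers a large family of candidate fibres $X_{c_\eps(\tau)}$, where the $c_\eps$ are homographies in one variable $\tau$. We choose the family so that the inverse images of the rational points of the degeneracy locus are all distinct, while the quadratic points have few inverse images. Matthiesen's theorem then lets us prescribe the contribution of the rational points to the obstruction independently for each candidate. The contributions of the quadratic points are unknown, but they form too few patterns to obstruct every candidate under every prescription.

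Several ingredients have earlier sources. The modification of local points at auxiliary places is Harari's \cite{har94}. Coherence and the change of component at such places are modelled on \cite[Proposition~2.1 and Theorem~5.5]{hww}. Identity~\eqref{eq:id} below is a form of Schinzel's substitution $t\mapsto t+P(t)$ \cite{sch}. Our family is a F\o lner-type set in the affine group, indexed by the lines of a Hales--Jewett cube, and the final count is of the kind used in Garden of Eden theorems \cite{cms}.

In \S\ref{sec:res} we study residues along reducible fibres. In \S\ref{sec:fib} we reduce Question~\ref{q} to finding a zero of an explicit function with values in a finite group. We recall Matthiesen's theorem in \S\ref{sec:lin} and prove Theorem~\ref{th:main} in \S\ref{sec:quad}. Schinzel's hypothesis is used in \S\ref{sec:sch}, and norm equations are treated in \S\ref{sec:app}.

\bigskip
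\emph{Notation and conventions.}
We fix an algebraic closure $\bar k$ of the number field $k$, and an embedding in $\bar k$ of the residue field $k(m)$ of each closed point $m\in\P^1_k$. For $m\in\A^1_k$, we write $a_m\in k(m)$ for the value of the coordinate $t$. Finite places are identified with normalised valuations. Characters are continuous and take values in $\Q/\Z$. If $\chi$ is unramified at $w$, then $\inv_w(x,\chi)=w(x)\chi(\Fr_w)$. The dual of a finite abelian group $A$ is $A^\vee$. A \emph{quadratic point} is a closed point of degree $2$. Until the end of \S\ref{sec:sch}, we fix $X$ and $f$ as in Question~\ref{q}.

\section{Residues along reducible fibres}\label{sec:res}

\subsection{Coherent and vertical classes}

Let $m\in\P^1_k$ be a closed point. Let $Y_m$ be the smooth locus of $X_m$, which is nonempty by \cite{ghs}. Write $\Sigma_m$ for the set of connected components of $\bar Y_m=Y_m\otimes_{k(m)}\bar k$. The fibre is split if $\Gal(\bar k/k(m))$ has a fixed point on $\Sigma_m$, and pseudo-split if each of its elements has one.

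A class $\alpha\in\Br(X_\eta)$ has a residue $\partial_m\alpha\in H^1(Y_m,\Q/\Z)$. Suppose that it vanishes on $\bar Y_m$. Each $C\in\Sigma_m$ descends to a geometrically connected variety over the fixed field of its stabiliser. On this variety, $\partial_m\alpha$ comes from a unique character $\chi_C$ of the stabiliser.

\begin{defn}\label{def:coh}
The class $\alpha$ is \emph{coherent at $m$} if $\partial_m\alpha$ vanishes on $\bar Y_m$ and $\chi_C(\sigma)=\chi_{C'}(\sigma)$ whenever $\sigma$ fixes both $C$ and $C'$. It is \emph{vertical at $m$} if $\partial_m\alpha$ comes from $H^1(k(m),\Q/\Z)$.
\end{defn}

Vertical classes are coherent. A coherent class is vertical exactly when the $\chi_C$ are the restrictions of a single character of $\Gal(\bar k/k(m))$. This is automatic if $X_m$ is split, since one of the stabilisers is then the whole group.

\subsection{Values over finite fields}\label{subsec:values}

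Let $A\subset\Br(X_\eta)$ be a finite subgroup. The homomorphism $\partial_m:A\to H^1(Y_m,\Q/\Z)$ defines an $A^\vee$-torsor $Z_m\to Y_m$. The groups $A^\vee$ and $\Gal(\bar k/k(m))$ act on the set $\pi_0(\bar Z_m)$ of its geometric connected components, and the two actions commute. Put
\[
I_m(\sigma)=\{\delta\in A^\vee\;;\;\sigma D=\delta D\text{ for some }D\in\pi_0(\bar Z_m)\}.
\]
This set depends only on the conjugacy class of $\sigma$. It is nonempty if and only if $\sigma$ fixes an element of $\Sigma_m$, and $0\in I_m(1)$.

Spread the torsor out to $\mathscr Z_m\to\mathscr Y_m$ over a ring of $S$-integers of $k(m)$. Every $\xi\in\mathscr Y_m(\F_w)$ then has a Frobenius element $\Fr_\xi\in A^\vee$.

\begin{lem}\label{lem:values}
\begin{enumerate}
\item For almost all places $w$ of $k(m)$, the set of the $\Fr_\xi$ with $\xi\in\mathscr Y_m(\F_w)$ is $I_m(\Fr_w)$.
\item A class $\alpha\in A$ is coherent at $m$ if and only if, viewed as a function on $A^\vee$, it is constant on each $I_m(\sigma)$. Its value there is then $\chi_C(\sigma)$, for any $C$ fixed by $\sigma$.
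\end{enumerate}
\end{lem}

\begin{proof}
An element $\delta$ occurs as some $\Fr_\xi$ if and only if the twist of $\mathscr Z_m\otimes\F_w$ by $\delta$ has a rational point. For almost all $w$, this twist is smooth and its geometric components correspond to those of $Z_m$. By the Lang--Weil estimates, it has a rational point exactly when one of them is defined over $\F_w$, that is, when $\delta\in I_m(\Fr_w)$. This proves (1).

If $\partial_m\alpha$ does not vanish on $\bar Y_m$, then $\alpha$ is nonzero on the stabiliser in $A^\vee$ of some $D\in\pi_0(\bar Z_m)$, so it is not constant on $I_m(1)$. If it does vanish, the values of $\alpha$ on $I_m(\sigma)$ are the $\chi_C(\sigma)$ with $\sigma C=C$. This proves (2).
\end{proof}

\section{Fibration theorem}\label{sec:fib}

\subsection{Set-up}\label{subsec:setup}

The group $\Br(X_\eta)/f^*\Br(\eta)$ is finite, as $X_\eta$ is rationally connected. Fix a finite subgroup $A\subset\Br(X_\eta)$ that maps onto it, and set $A_\coh=A\cap\Br_\coh(X_\eta)$. Choose a dense open $U\subset\P^1_k$ over which $f$ is smooth with geometrically integral fibres, and such that $A\subset\Br(f^{-1}(U))$. Let $M=\P^1_k\setminus U$. After shrinking $U$ and changing the coordinate, we may assume that $M$ contains a quadratic point and that $\infty\in U$. Put $U^0=U\setminus\{\infty\}$. The classes of $A$ have no residues over $U$, so they are vertical at all its closed points.

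Fix a finite Galois extension $J/k$ such that, for each $m\in M$, the field $J$ contains $k(m)$ and $\Gal(\bar k/J)$ acts trivially on $\pi_0(\bar Z_m)$. Set $G=\Gal(J/k)$ and $G_m=\Gal(J/k(m))$. Let $\Gamma_m\subset G_m$ be the set of elements that have a fixed point on $\Sigma_m$. By Lemma~\ref{lem:values}, for $\sigma\in\Gamma_m$, the elements of $I_m(\sigma)$ have a common restriction
\[
\phi_m(\sigma)\in A_\coh^\vee.
\]
The function $\phi_m$ is invariant under conjugation and $\phi_m(1)=0$. A class $\alpha\in A_\coh$ is vertical at $m$ if and only if $\sigma\mapsto\langle\alpha,\phi_m(\sigma)\rangle$ extends to a character of $G_m$.

Call a finite set $S$ of places of $k$ \emph{large} if it contains the archimedean places and those that ramify in $J$, and if the closure of $M\cup\{\infty\}$ in $\P^1_{\cO_S}$ is \'etale over $\cO_S$ and misses a point of $\P^1(\F_v)$ for each $v\notin S$. The $a_m$ are then integral outside $S$. For $v\notin S$ and $c\in k_v$, there is at most one pair $(m,w)$, with $m\in M$ and $w$ a place of $k(m)$ above $v$, such that $w(c-a_m)>0$. When it exists, $w$ has degree $1$ over $v$.

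Let $S$ be large. We say that $c\in U^0(k)$ is \emph{admissible} if $\Fr_w\in\Gamma_m$ whenever $m\in M$, the place $w$ of $k(m)$ is not above $S$, and $w(c-a_m)>0$. For admissible $c$, set
\begin{equation}\label{eq:Phi}
\Phi_m(c)=\sum_{w\nmid S}\max\big(0,w(c-a_m)\big)\,\phi_m(\Fr_w),\qquad
\Phi(c)=\sum_{m\in M}\Phi_m(c)\in A_\coh^\vee.
\end{equation}

\subsection{Reduction to the vanishing of $\Phi$}

\begin{thm}\label{th:fib}
Let $\mathscr V\subset X(\A_k)$ be an open subset that meets $X(\A_k)^{\Br(X)}$, and let $H\subset\P^1_k$ be a Hilbert subset. There exist a large set $S$ and nonempty open subsets $T_v\subset U^0(k_v)$, for $v\in S$, with the following properties.
\begin{enumerate}
\item For all $m\in M$, all characters $\chi$ of $G_m$ and all $(t_v)\in\prod_{v\in S}T_v$,
\begin{equation}\label{eq:vert}
\sum_{v\in S}\sum_{w|v}\inv_w(t_v-a_m,\chi)=0.
\end{equation}
\item If $c\in k$ lies in every $T_v$, is admissible and satisfies $\Phi(c)=0$, then $c\in H$ and $X_c(\A_k)^{\Br(X_c)}$ meets $\mathscr V$.
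\end{enumerate}
\end{thm}

\begin{proof}
By Harari's specialisation theorem \cite[Proposition~4.1]{hw}, we may shrink $H$ so that $A$ maps onto $\Br(X_c)/\Br(k)$ for all rational points $c$ of $H$. It is then enough to construct adelic points orthogonal to $A$. The set $S$ will be a disjoint union $S_0\cup S_1\cup S_2$.

\step{1}{The formal lemma.}

Let $X^0=f^{-1}(U^0)$. Let $A^+\subset\Br(X^0)$ be the finite group generated by $A$ and the classes $f^*\Cores_{k(m)/k}(t-a_m,\chi)$, for $m\in M$ and $\chi$ a character of $G_m$. Harari's formal lemma \cite[Th\'eor\`eme~1.4]{ct03} states that $X^0(\A_k)^{A^+}$ is dense in $X(\A_k)^{A^+\cap\Br(X)}$. We can therefore choose $(x_v)\in X^0(\A_k)^{A^+}$ in $\mathscr V$.

Choose a large set $S_0$ and a model $f:\mathscr X\to\P^1_{\cO_{S_0}}$, with $\mathscr X$ smooth and proper over $\cO_{S_0}$. Let $\mathscr U$ and $\mathscr U^0$ be the complements of the closures of $M$ and of $M\cup\{\infty\}$. Take for $\mathscr Y_m$ the part of the smooth locus of $f$ that lies over the closure of $m$. By enlarging $S_0$, we arrange that:
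\begin{itemize}
\item $\mathscr V$ contains $\prod_{v\in S_0}\mathscr V_v\times\prod_{v\notin S_0}X(k_v)$, for some neighbourhoods $\mathscr V_v$ of $x_v$;
\item $\sum_{v\in S_0}\inv_v\alpha(x_v)=0$ for all $\alpha\in A^+$;
\item $|A|$ is invertible in $\cO_{S_0}$ and $A\subset\Br(f^{-1}(\mathscr U))$;
\item the closed fibres of $f$ over $\mathscr U$ have smooth rational points;
\item the torsors $Z_m$ extend over $\mathscr Y_m$, and Lemma~\ref{lem:values}~(1) holds outside $S_0$.
\end{itemize}
For $v\in S_0$, the implicit function theorem gives a neighbourhood $T_v$ of $f(x_v)$ and a continuous section $s_v:T_v\to\mathscr V_v$ of $f$ through $x_v$. We shrink $T_v$ so that each class of $A^+$ is constant on the image of $s_v$. The places of $S_0$ then contribute $0$ to~\eqref{eq:vert}.

\step{2}{The Hilbert subset.}

There is a connected Galois \'etale cover of a dense open subset of $U^0$ such that $H$ contains every rational point whose decomposition group is the whole Galois group. By the geometric Chebotarev theorem \cite[Lemma~1.2]{eke}, each conjugacy class of that group is the Frobenius class of an $\F_v$-point for infinitely many $v$. Choose one such place and point for each class, the places being distinct and outside $S_0$. Let $S_1$ be the set of these places, and let $T_v\subset\mathscr U^0(\cO_v)$ be the residue discs of the chosen points. A subgroup of a finite group that meets all conjugacy classes is the whole group. Hence a rational point in all these discs belongs to $H$. The places of $S_1$ contribute $0$ to~\eqref{eq:vert}, since $t_v-a_m$ is a unit above them.

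\step{3}{Auxiliary places.}

Let $e=|A|\cdot|G|$. For each $m\in M$ and $\sigma\in\Gamma_m$, choose $e$ places $w$ of $k(m)$, of degree $1$ over $k$, with Frobenius conjugate to $\sigma$ in $G_m$. We require that the places $v$ of $k$ below all the chosen places be distinct and lie outside $S_0\cup S_1$. They form the set $S_2$. For such a place, put
\[
T_v=\{t_v\in\cO_v\;;\;w(t_v-a_m)=1\}.
\]
The places attached to $(m,\sigma)$ contribute $e\chi(\sigma)=0$ to~\eqref{eq:vert} for this $m$, and $0$ for the other points of $M$. Thus (1) holds.

Let $\Delta_m(\sigma)\subset A^\vee$ be the subgroup generated by the differences of elements of $I_m(\sigma)$. If $\delta_0\in I_m(\sigma)$, the iterated sumsets of $I_m(\sigma)-\delta_0$ increase, and they reach $\Delta_m(\sigma)$ after at most $|A|$ steps. Since $e\delta_0=0$, every element of $\Delta_m(\sigma)$ is a sum of exactly $e$ elements of $I_m(\sigma)$. Moreover, by Lemma~\ref{lem:values}~(2) and duality,
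\begin{equation}\label{eq:perp}
\sum_{m\in M}\sum_{\sigma\in\Gamma_m}\Delta_m(\sigma)=\mathrm{Ker}\big(A^\vee\to A_\coh^\vee\big).
\end{equation}

\step{4}{Construction of the adelic point.}

Let $c$ be as in (2). For $v\in S_0$, take $x'_v=s_v(c)$. These places contribute $0$ to the Brauer--Manin pairing with $A$.

Let $v\notin S_0$. If $c$ reduces modulo $v$ to a point of $\mathscr U$, lift a smooth rational point of the corresponding closed fibre to $x'_v\in X_c(k_v)$. The classes of $A$ vanish at $x'_v$ because $\Br(\cO_v)=0$. Otherwise $w(c-a_m)>0$ for a unique pair $(m,w)$ with $w|v$. We have $\Fr_w\in\Gamma_m$, by admissibility or by the choice of $S_2$, so $\mathscr Y_m(\F_w)$ is nonempty. By Hensel's lemma, any $\xi\in\mathscr Y_m(\F_w)$ lifts to some $x'_v\in X_c(k_v)$, and \cite[Corollaire~2.4.3]{har94} gives
\[
\inv_v\alpha(x'_v)=w(c-a_m)\,\langle\alpha,\Fr_\xi\rangle\qquad(\alpha\in A).
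\]
Make arbitrary choices of $\xi$ at the places outside $S$. Their total contribution is an element of $A^\vee$ whose restriction to $A_\coh$ is $\Phi(c)=0$. By~\eqref{eq:perp}, Step~3 and Lemma~\ref{lem:values}~(1), we can choose the points $\xi$ at the places of $S_2$ so as to cancel it. Then $(x'_v)$ lies in $X_c(\A_k)^A\cap\mathscr V$.
\end{proof}

From now on we fix $\mathscr V$, take for $H$ the Hilbert subset of Question~\ref{q}, and fix $S$ and $(T_v)$ as in Theorem~\ref{th:fib}. To answer the question positively, it suffices to find $c$ as in (2).

\subsection{Reciprocity}

Call $c\in k$ \emph{good} if it lies in every $T_v$, if it is admissible, and if every place $v\notin S$ with $v(c)<0$ splits completely in $J$.

\begin{lem}\label{lem:rec}
If $c$ is good and $\alpha\in A_\coh$ is vertical at $m\in M$, then $\langle\alpha,\Phi_m(c)\rangle=0$.
\end{lem}

\begin{proof}
Let $\chi$ be a character of $G_m$ that extends $\langle\alpha,\phi_m(\cdot)\rangle$. Global reciprocity and~\eqref{eq:vert} give
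$\sum_{w\nmid S}w(c-a_m)\chi(\Fr_w)=0$.
The terms with $w(c-a_m)<0$ vanish, as $\Fr_w=1$ for them. The remaining terms add up to $\langle\alpha,\Phi_m(c)\rangle$.
\end{proof}

\begin{cor}
Over any number field, Question~\ref{q} has a positive answer if all fibres of $f$ are pseudo-split and every class in $\Br_\coh(X_\eta)$ is vertical at all closed points.
\end{cor}

\begin{proof}
All points of $U^0(k)$ are admissible. Strong approximation on $\A^1_k$, off a place outside $S$ that splits completely in $J$, provides a good $c$. Lemma~\ref{lem:rec} shows that $\Phi(c)=0$.
\end{proof}

\section{Locally split values of linear forms}\label{sec:lin}

The analytic input for Theorem~\ref{th:main} is the following case of Conjecture~F.

\begin{conjlin}
Let $J/k$ be a finite Galois extension. Let $\ell_0,\dots,\ell_d$ be pairwise non-proportional linear forms on $k^2$. Let $\mathsf S$ be a finite set of places, containing the archimedean ones and those that ramify in $J$. Suppose that for $v\notin\mathsf S$, the $\ell_i$ have coefficients in $\cO_v$ and simultaneously take unit values at some point of $\cO_v^2$. For $v\in\mathsf S$, let $u_v\in k_v^2$ be such that every $\ell_i(u_v)$ is a norm from $(J\otimes_kk_v)^*$.

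Then there exists $c\in\P^1(k)$, arbitrarily close to $[u_v]$ for $v\in\mathsf S$, such that every $v\notin\mathsf S$ modulo which $c$ is a zero of some $\ell_i$ splits completely in $J$.
\end{conjlin}

To see that this follows from Conjecture~F for rational points, consider the equations $\ell_i(u)=N_{J/k}(z_i)$. Remove the locus where $u=0$ or some $z_i$ is a singular point of $\{N_{J/k}=0\}$. After a linear change of $u$, the result is one of the varieties $W$ of \cite[Definition~3.1]{hww}. The $u_v$ extend to an adelic point of $W$ that is integral outside $\mathsf S$, and Conjecture~F moves it slightly into a fibre over a rational point. At an integral point where $\ell_i(u)$ is not a unit, $z_i$ reduces to a smooth $\F_v$-point of $\{N_{J/k}=0\}$. This forces $J$ to have a place of degree $1$ over $v$.

\begin{thm}[Matthiesen \cite{mat}; see {\cite[Theorem~9.14 and Proposition~9.9]{hw}}]\label{th:mat}
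Conjecture~$\Flin$ holds for $k=\Q$.
\end{thm}

We shall use it in the following form.

\begin{lem}\label{lem:lin}
Assume Conjecture~$\Flin$ over $k$. Let $R\subset k$ be finite. Let $\mathsf S$ be a finite set of places, containing the archimedean ones and those that ramify in $J$, such that for $v\notin\mathsf S$ the set $R$ lies in $\cO_v$ and does not map onto $\F_v$. For $v\in\mathsf S$, let $\tau_v\in k_v\setminus(-R)$. Suppose that
\[
\sum_{v\in\mathsf S}\inv_v(\tau_v+\rho,\chi)=0
\]
for all $\rho\in R$ and all characters $\chi$ of $G$. Then there exists $\tau\in k$, arbitrarily close to $\tau_v$ for $v\in\mathsf S$, such that a place $v\notin\mathsf S$ splits completely in $J$ whenever $v(\tau)<0$ or $v(\tau+\rho)>0$ for some $\rho\in R$.
\end{lem}

\begin{proof}
Let $x_\rho$ be the id\`ele with components $\tau_v+\rho$ at $v\in\mathsf S$ and $1$ elsewhere. Its Artin symbol in $G^{\mathrm{ab}}$ is trivial. By class field theory, $b_\rho x_\rho=N_{J/k}(\zeta_\rho)$ for some $b_\rho\in k^*$ and some id\`ele $\zeta_\rho$ of $J$. The class group of $J$ is generated by primes above completely split places of $k$. After multiplying $\zeta_\rho$ by an element of $J^*$, and $b_\rho$ by its norm, we may therefore assume that $\zeta_\rho$ is a unit at all other finite places.

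Let $\mathsf S'$ be the finite set of places $v\notin\mathsf S$ at which some $b_\rho$ is not a unit. These places split completely in $J$. Apply Conjecture~$\Flin$ to the forms $\mu$ and $b_\rho(\lambda+\rho\mu)$, for $\rho\in R$, and to the set $\mathsf S\cup\mathsf S'$. For $v\in\mathsf S$ take $u_v=(\tau_v,1)$, and for $v\in\mathsf S'$ take any $u_v$ at which the forms do not vanish. The resulting point $\tau$ has the required properties.
\end{proof}

\section{Pseudo-split fibres over quadratic points}\label{sec:quad}

Write $M=M_1\cup M_2\cup M_3$, according to whether the degree is $1$, $2$ or at least $3$. Recall that $M_2$ is nonempty.

\subsection{A family of homographies}

For $y,h\in k$ and $q\in k^*$, the homography $c(\tau)=y+q/(\tau+h)$ satisfies
\begin{equation}\label{eq:id}
c(\tau)-a=(y-a)\,\frac{\tau+\rho}{\tau+h},\qquad\text{where }\rho=h+\frac q{y-a}.
\end{equation}
The next lemma produces many triples $(y,q,h)$ for which $\rho$ takes distinct values when $a$ is rational and few values when $a$ is quadratic.

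\begin{lem}\label{lem:family}
Let $\mathscr G\subset k\setminus M_1$ be an infinite set and let $\theta>0$. There exist a nonempty finite set $E$ and triples $(y_\eps,q_\eps,h_\eps)\in\mathscr G\times k^*\times k$, for $\eps\in E$, such that the elements
\[
\rho_{\eps,m}=h_\eps+\frac{q_\eps}{y_\eps-a_m}\in k(m)
\]
have the following properties.
\begin{enumerate}
\item The $\rho_{\eps,m}$ for $(\eps,m)\in E\times M_1$ are pairwise distinct, and differ from all the $h_{\eps'}$.
\item The set of pairs $(m,\rho_{\eps,m})$, for $(\eps,m)\in E\times M_2$, has at most $\theta|E|$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r=|M_2|$ and choose an integer $n\geq2r^2/\theta$. For $m\in M_2$, let $\bar a_m$ be the conjugate of $a_m$ and put $Q_m(t)=(t-a_m)(t-\bar a_m)$. We first work over the field of rational functions in indeterminates $y_1,\dots,y_n$.

For a map $\kappa$ from a subset of $\{1,\dots,n\}$ to $M_2$, set
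\[
q_\kappa=\prod_jQ_{\kappa(j)}(y_j)^{-1},
\]
where $j$ runs over the domain of $\kappa$. Let $\Theta$ be the finite set of the functions $q_\kappa y_s$, for $\kappa\in M_2^n$ and $1\leq s\leq n$. It generates a free abelian group of finite rank. A sufficiently large box $B$ in this group satisfies $|B+\Theta|\leq2|B|$.

Let $E$ be the set of triples $\eps=(s,\kappa,h)$, where $1\leq s\leq n$, where $\kappa$ is a map $\{1,\dots,n\}\setminus\{s\}\to M_2$, and where $h\in B$. Thus $|E|=nr^{n-1}|B|$. Put
\[
(y_\eps,q_\eps,h_\eps)=(y_s,q_\kappa,h).
\]

Let $m\in M_2$, and let $\kappa'\in M_2^n$ be the extension of $\kappa$ with $\kappa'(s)=m$. Since $1/(y_s-a_m)=(y_s-\bar a_m)/Q_m(y_s)$, we have
\[
\rho_{\eps,m}=(h+q_{\kappa'}y_s)-q_{\kappa'}\bar a_m.
\]
The term in parentheses lies in $B+\Theta$, and there are $r^n$ possibilities for $\kappa'$. The number of pairs in (2) is therefore at most
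\[
r\cdot r^n\cdot2|B|=\frac{2r^2}n|E|\leq\theta|E|.
\]

Now let $m\in M_1$. The elements of $B$ and the $q_\kappa$ have no pole along any of the hyperplanes $y_j=a_{m'}$ with $m'\in M_1$. The function $\rho_{\eps,m}$ has a pole along exactly one of them, namely $y_s=a_m$. It therefore lies outside $B$, and it determines $s$ and $m$. As $q_\kappa$ does not involve $y_s$, the residue of $\rho_{\eps,m}$ in the variable $y_s$ at this pole is $q_\kappa$. This determines $\kappa$ by unique factorisation, and then $h$. So (1) holds.

Finally, $\mathscr G^n$ is Zariski dense in $\A^n_k$. We can thus specialise $(y_1,\dots,y_n)$ to a point of $\mathscr G^n$ at which the finitely many inequations in (1) still hold. Property (2) survives any specialisation.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{th:quad}
Assume Conjecture~$\Flin$ over $k$. If conditions {\upshape(a), (b), (c)} of Theorem~\ref{th:main} hold, then Question~\ref{q} has a positive answer.
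\end{thm}

Together with Theorem~\ref{th:mat}, this proves Theorem~\ref{th:main}.

\begin{proof}
By Theorem~\ref{th:fib}, it suffices to find a good $c$ with $\Phi(c)=0$. Condition (a) says that $\Gamma_m=G_m$ for $m\notin M_1$, so admissibility only concerns $M_1$.

\step{1}{The possible values of $\Phi$.}

Let $A_0\subset A_\coh$ consist of the classes that are vertical at all points of $M_1$, and let $\Xi\subset A_\coh^\vee$ be its annihilator. By (b) and (c), the classes of $A_0$ are vertical at all points of $M$. Lemma~\ref{lem:rec} and (b) now show that every good $c$ satisfies
\begin{equation}\label{eq:inXi}
\Phi(c)\in\Xi,\qquad\Phi_m(c)=0\ \text{ for }m\in M_3.
\end{equation}

For $m\in M_1$, we have $G_m=G$. Let $\Xi_m$ be the set of the sums $\sum_i\phi_m(\sigma_i)$, where $(\sigma_i)$ is a finite family of elements of $\Gamma_m$ whose images in $G^{\mathrm{ab}}$ add up to $0$. It is a submonoid of the finite group $A_\coh^\vee$, hence a subgroup. If $\alpha\in A_\coh$ annihilates $\Xi_m$, the rule $\sum\sigma_i\mapsto\sum\langle\alpha,\phi_m(\sigma_i)\rangle$ defines a homomorphism on the subgroup of $G^{\mathrm{ab}}$ generated by $\Gamma_m$. This extends to a character of $G$, so $\alpha$ is vertical at $m$. By duality,
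\begin{equation}\label{eq:Xi}
\Xi\subset\sum_{m\in M_1}\Xi_m.
\end{equation}

\step{2}{The candidates.}

Apply Lemma~\ref{lem:lin} to the set $\{-a_m\,;\,m\in M_1\}$, to $S$, and to arbitrary points of the $T_v$. Its hypothesis is~\eqref{eq:vert}, and the points it produces are good. Hence the set $\mathscr G$ of good points is infinite.

Choose $\theta>0$ so small that
\begin{equation}\label{eq:theta}
(|\Xi|-1)\,|A|^\theta<|\Xi|,
\end{equation}
and apply Lemma~\ref{lem:family}. Define $\rho_{\eps,m}$ by the same formula for all $m\in M$, and set
\[
c_\eps(\tau)=y_\eps+\frac{q_\eps}{\tau+h_\eps},\qquad
R=\{h_\eps\,;\,\eps\in E\}\cup\{\rho_{\eps,m}\,;\,\eps\in E,\ m\in M_1\}.
\]
Choose a finite set of places $S'\supset S$ such that for $v\notin S'$:
\begin{itemize}
\item the $q_\eps$ and the $y_\eps-a_m$, for $m\in M$, are units above $v$;
\item $R\subset\cO_v$, and the map $R\to\F_v$ is injective and not surjective.
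\end{itemize}

For $v\in S'$, let $\tau_v$ be a $|G|$-th power in $k_v$ of very large absolute value. Then $\tau_v+\rho$ is a nonzero $|G|$-th power for all $\rho\in R$, and $c_\eps(\tau_v)$ is very close to $y_\eps$. We may thus assume that for all $\eps\in E$ and all $\tau$ near $\tau_v$,
\begin{equation}\label{eq:close}
\begin{cases}
c_\eps(\tau)\in T_v&\text{if }v\in S,\\
w(c_\eps(\tau)-a_m)=w(y_\eps-a_m)\text{ for all }m\in M,\ w|v&\text{if }v\in S'\setminus S.
\end{cases}
\end{equation}

\step{3}{Prescribing the contribution of the rational points.}

Let $\xi=(\xi_\eps)\in\Xi^E$ be arbitrary. By~\eqref{eq:Xi}, we can write
\[
\xi_\eps=\sum_{m\in M_1}\sum_i\phi_m(\sigma_{\eps,m,i}),
\]
where for each $(\eps,m)$ the $\sigma_{\eps,m,i}\in\Gamma_m$ add up to $0$ in $G^{\mathrm{ab}}$. Choose pairwise distinct places $v_{\eps,m,i}\notin S'$ with Frobenius conjugate to $\sigma_{\eps,m,i}$. At $v=v_{\eps,m,i}$, choose $\tau_v\in\cO_v$ with $v(\tau_v+\rho_{\eps,m})=1$. Then $\tau_v+\rho$ is a unit for every other $\rho\in R$.

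Let $S''$ be the union of $S'$ and these places. We check that $(\tau_v)_{v\in S''}$ satisfies the hypothesis of Lemma~\ref{lem:lin} for $R$. The places of $S'$ contribute nothing. By Lemma~\ref{lem:family}~(1), the others contribute $0$ if $\rho=h_\eps$, and $\sum_i\chi(\sigma_{\eps,m,i})=0$ if $\rho=\rho_{\eps,m}$. We obtain $\tau\in k$, close enough to the $\tau_v$ that~\eqref{eq:close} and the valuations just described hold for $\tau$.

We claim that every $c_\eps=c_\eps(\tau)$ is good. At the places of $S'$, the required conditions follow from~\eqref{eq:close}, since $y_\eps$ is good. Let $v\notin S'$, let $m\in M$ and let $w|v$. By~\eqref{eq:id},
\[
w(c_\eps-a_m)=w(\tau+\rho_{\eps,m})-w(\tau+h_\eps).
\]
If $v(\tau)<0$, the right-hand side is $0$. Otherwise both valuations on the right are nonnegative, and at most one is positive, because $\rho_{\eps,m}-h_\eps$ is a unit. In either case,
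\begin{equation}\label{eq:mult}
\max\big(0,w(c_\eps-a_m)\big)=\max\big(0,w(\tau+\rho_{\eps,m})\big).
\end{equation}
If $v(c_\eps)<0$, then $v(\tau+h_\eps)>0$, so $v\notin S''$ and $v$ splits completely in $J$. For $m\in M_1$, the integer~\eqref{eq:mult} equals $1$ at the places $v_{\eps,m,i}$, and any other place outside $S'$ at which it is positive splits completely in $J$. This proves the claim.

For $m\in M_2$ and $x\in k(m)^*$, put
\[
\Psi_m(x)=\sum_{w\nmid S'}\max\big(0,w(x)\big)\,\phi_m(\Fr_w)\in A_\coh^\vee.
\]
We now compute $\Phi(c_\eps)$. By~\eqref{eq:close}, and since $y_\eps-a_m$ is a unit outside $S'$, the places above $S'\setminus S$ contribute $\Phi_m(y_\eps)$ to $\Phi_m(c_\eps)$. By~\eqref{eq:mult}, the other places contribute $\xi_\eps$ in total for the points of $M_1$, and $\Psi_m(\tau+\rho_{\eps,m})$ for each $m\in M_2$. By~\eqref{eq:inXi}, the points of $M_3$ contribute to neither $\Phi(c_\eps)$ nor $\Phi(y_\eps)$. Hence
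\begin{equation}\label{eq:key}
\Phi(c_\eps)=\Phi(y_\eps)+\xi_\eps+\sum_{m\in M_2}\Psi_m(\tau+\rho_{\eps,m})\qquad\text{for all }\eps\in E.
\end{equation}

\step{4}{Counting.}

Suppose that $\Phi(c)\neq0$ for every good $c$. For each $\xi\in\Xi^E$, choose $\tau$ as in Step~3 and record two pieces of data:
\begin{itemize}
\item the family $(\Phi(c_\eps))_{\eps\in E}$, which lies in $(\Xi\setminus\{0\})^E$ by~\eqref{eq:inXi};
\item the function $(m,\rho)\mapsto\Psi_m(\tau+\rho)$ on the set of pairs of Lemma~\ref{lem:family}~(2), for which there are at most $|A|^{\theta|E|}$ possibilities.
\end{itemize}
The $\Phi(y_\eps)$ do not depend on $\xi$, so~\eqref{eq:key} recovers $\xi$ from these data. It follows that
\[
|\Xi|^{|E|}\leq(|\Xi|-1)^{|E|}\,|A|^{\theta|E|},
\]
which contradicts~\eqref{eq:theta}.
\end{proof}

\section{From Schinzel's hypothesis}\label{sec:sch}

We use the homogeneous hypothesis $(\mathrm{HH}_1)$, which follows from Schinzel's hypothesis (see \cite[\S9.2.1]{hw}). It concerns finitely many irreducible forms $P_i\in k[\lambda,\mu]$ and a finite set of places $\mathsf S$, containing the archimedean ones, outside which the $P_i$ are integral and can simultaneously take unit values. Given nonzero $u_v\in k_v^2$ for $v\in\mathsf S$, it provides $u\in\cO_{\mathsf S}^2$ such that each $P_i(u)$ is a uniformiser at one place outside $\mathsf S$ and a unit at the others. The vector $u$ is arbitrarily close to $u_v$ at the finite places of $\mathsf S$. The same holds at the archimedean places after multiplying $u$ by a scalar, which is positive at the real places.

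The next theorem steers the one uncontrolled prime into a favourable coset of the commutator subgroup. For a single component, this idea appears in \cite{wei} and \cite[Theorem~9.6]{hw}.

\begin{thm}\label{th:sch}
Assume $(\mathrm{HH}_1)$. Question~\ref{q} has a positive answer if, for every closed point $m$:
\begin{enumerate}
\item some coset of the closed commutator subgroup of $\Gal(\bar k/k(m))$ consists of elements that have a fixed point on $\Sigma_m$;
\item every class in $\Br_\coh(X_\eta)$ is vertical at $m$.
\end{enumerate}
\end{thm}

\begin{proof}
For $m\in M$, choose $\sigma_m\in G_m$ with $\sigma_m[G_m,G_m]\subset\Gamma_m$. Choose places $w_m$ of $k(m)$, of degree $1$ over pairwise distinct places $v_m\notin S$, with Frobenius conjugate to $\sigma_m$. Choose $t_{v_m}\in\cO_{v_m}$ with $w_m(t_{v_m}-a_m)=2|G|-1$, and choose $t_v\in T_v$ for $v\in S$.

Apply $(\mathrm{HH}_1)$ to the forms $N_{k(m)/k}(\lambda-a_m\mu)$ for $m\in M$, to the set $\mathsf S=S\cup\{v_m\,;\,m\in M\}$, and to the vectors $u_v=(t_v,1)$. We obtain $(\lambda,\mu)$ such that $c=\lambda/\mu$ lies in all the $T_v$. Outside $\mathsf S$, the element $\lambda-a_m\mu$ is a uniformiser at one place $w'_m$ and a unit at the others. As one of the forms is quadratic, $\lambda$ and $\mu$ are coprime outside $\mathsf S$. Hence $\max(0,w(c-a_m))=w(\lambda-a_m\mu)$ for all $w\nmid S$.

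For any character $\chi$ of $G_m$, global reciprocity for $(\lambda-a_m\mu,\chi)$ and~\eqref{eq:vert} give
\[
(2|G|-1)\chi(\sigma_m)+\chi(\Fr_{w'_m})=0.
\]
Thus $\Fr_{w'_m}\in\sigma_m[G_m,G_m]$, and $c$ is admissible. For $\alpha\in A_\coh$, condition (2) allows us to take for $\chi$ an extension of $\langle\alpha,\phi_m(\cdot)\rangle$. The same equation then reads $\langle\alpha,\Phi_m(c)\rangle=0$. So $\Phi(c)=0$, and Theorem~\ref{th:fib} applies.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Fibres of norm equations}

Let $L$ be a nonzero \'etale $k$-algebra and let $P\in k[t]$ be nonzero. Let $X$ be a smooth and proper model of
\begin{equation}\label{eq:norm}
N_{L/k}(z)=P(t).
\end{equation}
Conjecture~\ref{conj:ct} is a birational invariant \cite[Remark~2.4~(iv)]{wit}. We may therefore assume that $X$ contains the smooth locus of the affine variety~\eqref{eq:norm} and that $t$ extends to a morphism $f:X\to\P^1_k$. Almost all fibres of $f$ are smooth compactifications of torsors under a torus. Their rational points are dense in their Brauer--Manin sets \cite[Theorem~6.3.1]{sko}, so we are in the setting of Question~\ref{q}.

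\begin{lem}\label{lem:split}
Let $m\in\P^1_k$ be a closed point and let $e$ be the order of $P$ at $m$. Let $F$ be an algebraic extension of $k(m)$, and write $L\otimes_kF=\prod F_i$ as a product of fields. If the gcd of the $[F_i:F]$ divides $e$, then $X_m\otimes_{k(m)}F$ is split.
\end{lem}

\begin{proof}
Write $P=u\pi^e$, where $\pi$ is a uniformiser at $m$, and write $e=\sum n_i[F_i:F]$. The substitution $z=(\pi^{n_i})_i\,z'$ turns~\eqref{eq:norm} into $N(z')=u$. Let $F'$ be the function field of the smooth, geometrically integral $F$-variety $N(z')=u(m)$. By Hensel's lemma, $X_\eta$ has an $F'((\pi))$-point. By properness, this point extends to a section of $f$ over $F'[[\pi]]$. Since $X$ is smooth, the section meets $X_m$ at a point where $f$ is smooth. Thus $Y_m(F')$ is nonempty. As $F$ is algebraically closed in $F'$, some component of $Y_m\otimes_{k(m)}F$ is geometrically connected.
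\end{proof}

\begin{lem}\label{lem:root}
Let $m_0$ be a simple rational root of $P$. Any $\alpha\in\Br(X_\eta)$ that is vertical at $m_0$ belongs to $f^*\Br(\eta)$.
\end{lem}

\begin{proof}
Let $\widehat T$ be the character group of the norm $1$ torus of $L/k$. By \cite[(2.2), (2.3)]{hww}, the quotient $\Br(X_\eta)/f^*\Br(\eta)$ embeds into $H^2(k(t),\widehat T)$, and its image comes from $H^2(k,\widehat T)$. The natural map $H^1(L,\Q/\Z)\to H^2(k,\widehat T)$ is onto \cite[Remark~2.5]{hww}. By \cite[Lemma~2.2]{hww}, we can therefore write
\[
\alpha=\Cores_{L/k}(z,\chi)+f^*\beta,\qquad\chi\in H^1(L,\Q/\Z),\quad\beta\in\Br(\eta).
\]
The variety $Y_{m_0}$ contains the smooth locus of $\{N_{L/k}(z)=0\}$, whose algebra of constants is $L$. The residue of $\Cores_{L/k}(z,\chi)$ along it is $\chi$, by the computation of \cite[Proposition~3.7]{hww}. If $\alpha$ is vertical at $m_0$, it follows that $\chi$ comes from some $\psi\in H^1(k,\Q/\Z)$. Then $\Cores_{L/k}(z,\chi)=(P(t),\psi)$, by the projection formula.
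\end{proof}

\subsection{Statements and examples}

\begin{cor}\label{cor:norm}
Let $k=\Q$. Suppose that $P$ has a simple rational root and no irreducible factor of degree $\geq3$. Suppose also that for every irrational root $a$ of $P$ and every $\sigma\in\Gal(\bar\Q/\Q(a))$, the gcd of the lengths of the orbits of $\sigma$ on $\Hom(L,\bar\Q)$ divides the multiplicity of $a$. Then $X(\Q)$ is dense in $X(\A_\Q)^{\Br(X)}$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:split} with $F=k(m)$, the fibres over the points of $\A^1_\Q$ where $P$ does not vanish are split. By the same lemma, with $F$ the fixed field of $\sigma$, the fibres over the quadratic zeros of $P$ are pseudo-split. So (a) and (b) of Theorem~\ref{th:main} hold. Lemma~\ref{lem:root} gives (c).
\end{proof}

\begin{example}
Take $L=\Q[x]/(x^2-a)\times\Q[x]/(x^2-b)\times\Q[x]/(x^2-ab)$. Every automorphism of $\bar\Q$ fixes one of $\sqrt a$, $\sqrt b$, $\sqrt{ab}$, so the gcd is always $1$. This proves Corollary~\ref{cor:intro}.
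\end{example}

\begin{example}
Let $L/\Q$ be Galois, with group of exponent $e$. Corollary~\ref{cor:norm} applies to
\[
N_{L/\Q}(z)=P_1(t)P_2(t)^e,
\]
where $P_1$ is a product of linear factors with at least one simple root, and $P_2$ is any product of irreducible quadratic polynomials. If $L/\Q$ is abelian and not cyclic, the smooth fibres carry non-constant Brauer classes \cite[Remarks~2.8]{hww}.
\end{example}

\begin{cor}\label{cor:prime}
Assume $(\mathrm{HH}_1)$. Let $L/k$ be a field extension of prime degree $p$, with Galois closure $\widetilde L$. Suppose that for $K=k$, and for $K=k(a)$ with $a$ any root of $P$, the subgroup $\Gal(\widetilde LK/K)$ of $S_p$ is not both transitive and perfect. Then $X(k)$ is dense in $X(\A_k)^{\Br(X)}$.
\end{cor}

\begin{proof}
As $p$ is prime, $\Br(X_\eta)=f^*\Br(\eta)$ by \cite[(2.2) and Proposition~2.6~(iii)]{hww}. So condition (2) of Theorem~\ref{th:sch} holds. By Lemma~\ref{lem:split}, we need only check (1) at $\infty$ and at the zeros of $P$.

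Let $m$ be such a point and let $\Pi=\Gal(\widetilde Lk(m)/k(m))$. The orbit lengths of an element of $\Pi$ have gcd $1$ unless it is a $p$-cycle. By Lemma~\ref{lem:split} again, it suffices to find a coset of $[\Pi,\Pi]$ that contains no $p$-cycle. If $\Pi$ is intransitive or abelian, the trivial coset will do. Otherwise $[\Pi,\Pi]$ is a nontrivial normal subgroup of a primitive group, so it is transitive. It then contains a Sylow $p$-subgroup of $\Pi$, hence all the $p$-cycles of $\Pi$. By assumption it is a proper subgroup, and any nontrivial coset will do.
\end{proof}

Under the hypotheses of Theorem~\ref{th:sp}, each group $\Gal(\widetilde LK/K)$ contains an odd permutation and so is not perfect. That theorem follows.

\subsection{Further comments}

The restriction to quadratic points enters only through Lemma~\ref{lem:family}~(2). Two homographies pull a geometric point back to the same point exactly when they differ by an element of its stabiliser in $\mathrm{PGL}_2(k)$. This stabiliser is the group of rational points of a torus in degree $2$, and it is trivial in higher degree. The argument therefore cannot treat~\eqref{eq:ex} for arbitrary $P$. That case asks for control of a parity of prime factors along the values of an arbitrary polynomial, a problem of the same type as Chowla's conjecture.

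\end{document}
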